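# Sparse Johnson–Lindenstrauss Transforms and Matrix Concentration from a Nearly Logarithmic Seed

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Random projections, subspace embeddings and spectral sparsifiers all rest on the concentration of a sum of independent random matrices. Derandomizing such a sum by limited independence costs a *product* of two logarithms in random bits. We reduce this to nearly their *sum*. We construct an explicit generator that preserves the matrix Bernstein inequality for $n$ matrices of order $D$, with failure probability $\delta$, from $O(\log n+\log\frac{D}{\delta}\log\log\frac{D}{\delta})$ bits plus a constant multiple of the bits needed for one summand. The variance term is preserved up to a constant, and the range term up to a polylogarithmic factor.

As a consequence we obtain a Johnson–Lindenstrauss transform with the optimal number of rows, $\tilde O(\frac1\epsilon)$ non-zero entries per column, and seed length $O(\log d+\log\frac1{\epsilon\delta}\log\log\frac1{\epsilon\delta})$. We also obtain sparse subspace embeddings of nearly optimal dimension from a nearly logarithmic seed. Finally, we compute spectral sparsifiers of $N$-vertex graphs with $\tilde O(N/\epsilon^2)$ edges in deterministic space $O(\log N\log\log N)$.

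## 1. INTRODUCTION

The Johnson–Lindenstrauss (JL) lemma provides a random linear map from $\mathbb R^d$ to $\mathbb R^k$, with $k=O(\frac1{\epsilon^2}\log\frac1\delta)$, that preserves the length of any fixed vector up to $1\pm\epsilon$ with probability $1-\delta$. This number of rows is optimal [10, 11]. Dasgupta, Kumar, and Sarlós [5] showed that $\tilde O(\frac1\epsilon)$ non-zero entries per column suffice, so that the image of a vector can be updated quickly in a stream. A streaming algorithm must regenerate each column from a short seed, and they asked for an efficient derandomization.

Kane and Nelson [12] gave one with $O(\log\frac1\delta\log d)$ bits. Non-constructively, $O(\log\frac d\delta)$ bits are enough. The same quadratic gap appears for subspace embeddings and graph sparsification, and it has a common cause. Concentration is proved through a moment of logarithmic order, and each degree of independence costs logarithmically many bits.

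**Our results.** We close this gap up to a doubly logarithmic factor. Our main result, Theorem 2, is a generator for arbitrary sums of bounded, independent random matrices. To our knowledge it is the first with a nearly logarithmic seed. It is built from bounded-independence hash tables alone.

The generator hashes the summands into $m$ buckets, treats each bucket as a new summand, and repeats with about $\sqrt m$ buckets. Each round can afford independence of order only $q\approx\log(D/\delta)/\log m$. Hence we need bad events to have probability $m^{-\Omega(q)}$.

For scalars, one argues that there are few large summands and that at most $q$ of them collide. For matrices this is false: all the summands may be large, each in its own direction. The trace method does not repair the argument, because it gives probability $m^{-\Omega(q)}$ only for deviations of size $m^{\Omega(1)}$.

Two ideas replace the scalar argument. First, if a sum is much larger than its square function, then it can be split into $q$ disjoint parts whose *product* is large. This product has low degree and a very small second moment. Second, we do not discard colliding summands. We remove from each bucket the *subspace* on which its summands interact, and use the first idea to show that these subspaces have little overlap.

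**Implications for dimension reduction.** When $\epsilon$ and $\delta$ are inverse polynomials in $d$, the constructions of [11, 12] use $\Theta(\log^2d)$ bits. Ours uses $O(\log d\log\log d)$ bits, with the optimal number of rows and $\tilde O(\frac1\epsilon)$ update time. The same seed length suffices to preserve a whole $r$-dimensional subspace with $\tilde O(r/\epsilon^2)$ rows.

We do not reach the optimal seed length $O(\log\frac d\delta)$. Also, the powers of the logarithms in our sparsity bounds are large, and we have not tried to optimize them.

**Related work.** Clarkson and Woodruff [3] derandomized dense sign matrices with $O(\log\frac1\delta\log d)$ bits. Karnin, Rabani, and Shpilka [13] used $(1+o(1))\log d+O(\log^2\frac1{\epsilon\delta})$ bits. Kane, Meka, and Nelson [11] used $O(\log d+\log\frac1\delta\log k)$ bits. These matrices are not sparse. For a single vector, the bound of [11] is at least as good as ours when $\epsilon$ or $\delta$ is a constant.

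The transform of [12] has $O(\frac1\epsilon\log\frac1\delta)$ non-zeros per column, which is better than our sparsity by logarithmic factors. Sparse subspace embeddings of nearly optimal dimension are due to Nelson and Nguyen [15], whose analysis uses $O(\log\frac r\delta)$-wise independence. The dimension and sparsity have since been sharpened; see Cohen [4] and the recent preprint of Heidary [9].

For scalar sums, Gopalan, Kane, and Meka [8] gave generators with a nearly logarithmic seed. Their generator could be used in Section 4 to prove Theorem 1 with further doubly logarithmic factors, but it is a result about scalars only. Shrinking a problem in rounds while raising the independence is an idea from [11] and from Celis, Reingold, Segev, and Wieder [1]. Shrinking both the number of variables and their alphabet is an idea from [8].

For matrices, the pessimistic estimators of Wigderson and Xiao [20] must be given the summands. The expander bound of Garg, Lee, Song, and Srivastava [7] spends fresh bits on every summand. The samplers of Xun and Zuckerman [21] have a logarithmic seed and estimate the mean of a bounded matrix-valued function, but they do not give a bound in terms of the variance.

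Our splitting lemma plays the role that elementary symmetric polynomials play in the scalar bounds of Schmidt, Siegel, and Srinivasan [17]. Products with distinct indices are also central to Pisier's inequality [16]. Interpolation in the reciprocal of a size parameter, which we use in Lemma 8, is borrowed from Chen, Garza-Vargas, Tropp, and van Handel [2].

## 2. MAIN RESULTS

Throughout, $0<\epsilon,\delta<\frac14$, and $\|\cdot\|$ is the Euclidean or operator norm. We write $\log$ for the natural logarithm and $\lg$ for the binary one. All implied constants are absolute.

**Theorem 1** *Let $L=\log\frac1{\epsilon\delta}$. There is a random $k\times d$ matrix $\Phi$, with $k=O(\frac1{\epsilon^2}\log\frac1\delta)$, that is determined by $O(\log d+L\log L)$ random bits and has the following property. For every $x\in\mathbb R^d$, with probability at least $1-\delta$,*
$$(1-\epsilon)\|x\|^2\le\|\Phi x\|^2\le(1+\epsilon)\|x\|^2.\tag{1}$$
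*Each column has $O(L^{144}/\epsilon)$ non-zero entries and can be computed from the seed in time $\frac1\epsilon(L+\log d)^{O(1)}$.*

We derive this from a general statement. A *system* is a list of functions $f_1,\dots,f_n$ from $\{0,1\}^\ell$ to real symmetric $D\times D$ matrices, each with mean zero under the uniform distribution. It has *range* $R$ and *variance* $v$ if
$$\|f_i(z)\|\le R\ \text{ for all } i,z,\qquad\Big\|\sum_i\mathbb E f_i^2\Big\|\le v.$$

**Theorem 2** *There are constants $C$ and $p_0$ such that the following holds for all integers $n,\ell\ge1$ and $p\ge p_0$. There is a generator that maps*
$$w=O(\ell+\log n+p\log p)$$
*random bits to $Z_1,\dots,Z_n\in\{0,1\}^\ell$ so that, for every system with $D\le e^p$, range $R$, and variance $v$,*
$$\Pr\Big[\Big\|\sum_if_i(Z_i)\Big\|>C\sqrt{pv}+p^{47}R\Big]\le e^{-p}.$$
*The $Z_i$ are uniform and 4-wise independent. Each can be computed from the seed in time $w^{O(1)}$ and space $O(w)$.*

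The generator does not depend on the system. For fully independent $Z_i$, the matrix Bernstein inequality gives the threshold $O(\sqrt{pv}+pR)$.

Two applications of Theorem 2 give an embedding for subspaces.

**Theorem 3** *Let $1\le r\le d$ and $L=\log\frac r{\epsilon\delta}$. There is a random $k\times d$ matrix $\Phi$ with $s$ non-zero entries per column, where*
$$s=O\Big(\frac{L^{143}}\epsilon\Big),\qquad k=O\Big(\frac r{\epsilon^2}\log\frac r\delta+rs\Big),$$
*that is determined by $O(\log d+L\log L)$ random bits and has the following property. For every $r$-dimensional subspace of $\mathbb R^d$, with probability at least $1-\delta$, (1) holds for all $x$ in the subspace. Each column can be computed in time $\frac1\epsilon(L+\log d)^{O(1)}$.*

The application to graphs is Theorem 13 in Section 6.

## 3. PROOF OF THEOREM 2

### 3.1 Preliminaries

In this section and the appendix, $p$ is sufficiently large, $D\le e^p$, and $q$ is an integer with $1\le q\le p$. We use two inequalities of Tropp [19, Theorems 1.3 and 1.4].

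**Theorem 4 (Matrix Hoeffding and Bernstein)** *Let $X_i$ be independent, mean-zero, symmetric $D\times D$ random matrices.*

(i) *If $X_i^2\preceq A_i^2$ for fixed symmetric $A_i$, then*
$$\Pr\Big[\Big\|\sum X_i\Big\|\ge t\Big]\le2D\exp\Big(-\frac{t^2}{8\|\sum A_i^2\|}\Big).$$

(ii) *If $\|X_i\|\le R$ and $\|\sum\mathbb EX_i^2\|\le v$, then*
$$\Pr\Big[\Big\|\sum X_i\Big\|\ge t\Big]\le2D\exp\Big(-\frac{t^2}{2v+2Rt/3}\Big).$$

Integrating (ii) gives a constant $C_0$ such that
$$\Big(\mathbb E\Big\|\sum X_i\Big\|^j\Big)^{1/j}\le C_0(\sqrt{pv}+pR)\qquad\text{for }1\le j\le4p.\tag{2}$$

A table of $N$ uniform, $t$-wise independent $\ell$-bit entries can be generated from $O(t(\ell+\log N))$ bits, by evaluating a random polynomial over a binary field. If a random variable is a sum of terms that each depend on at most $t$ entries, its expectation is the same as under full independence.

### 3.2 Notation

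A *round* has a parameter $m\le2^p$, which is a power of two. Put
$$M=m^6,\qquad q=\lceil30p/\lg m\rceil.$$
The round consists of two independent tables, each $12q$-wise independent:
$$h:[n]\to[m],\qquad g:[n]\times[M]\to\{0,1\}^\ell.$$
It maps an input $z=(z_1,\dots,z_m)\in[M]^m$ to the output
$$Z_i=g(i,z_{h(i)}),\qquad i\in[n].\tag{3}$$
For every fixed $z$, the pairs $(Z_i,h(i))$ are uniform and $12q$-wise independent. Indeed, once $h$ is fixed, (3) reads $n$ distinct entries of $g$.

Given symmetric matrices $X_1,\dots,X_n$ of norm at most 1 and a hash function $h$, we attach the following symmetric matrices to bucket $b$. All sums run over indices in $h^{-1}(b)$.
$$Y_b=\sum_iX_i,\qquad Q_b=\sum_iX_i^2,$$
$$\Delta_b=\sum_{i\ne j}X_iX_j=Y_b^2-Q_b,\qquad\Gamma_b=\sum_{i\ne j}X_i^2X_j^2=Q_b^2-\sum_iX_i^4,$$
$$\Theta_b=\Delta_b^2+\Gamma_b^2,\qquad W_b=\Theta_b+Y_b\Theta_bY_b.$$
Let $P_b$ be the orthogonal projection onto the span of the eigenvectors of $\Theta_b$ with eigenvalue greater than 1. The *exceptional part* of the bucket is
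$$J_b=\tfrac12(Y_bP_b+P_bY_b).$$

**Definition 5 (Alignment)** *A family of symmetric matrices $H_1,\dots,H_N$ is aligned if*
$$\Big\|\sum_jH_j\Big\|\ge p^3\max\Big\{1,\Big\|\sum_jH_j^2\Big\|^{1/2}\Big\}.$$

If $0\preceq H_j\preceq\rho I$ with $\rho\ge1$, then $\sum H_j^2\preceq\rho\sum H_j$. For such a family,
$$\Big\|\sum_jH_j\Big\|\ge p^6\rho\quad\Longrightarrow\quad\text{the family is aligned.}\tag{4}$$

### 3.3 Proof details

Lemma 6 bounds the probability of alignment. Lemma 7 shows that a bucket has norm at most 2 once its exceptional part is removed, and that the polynomial $W_b$ controls this part. Lemmas 8 and 9 bound the sum of the exceptional parts. Lemma 10 controls the mean and variance after a round. Lemma 11 combines these facts into a reduction to a smaller system, which we then iterate.

For a coloring $c:[N]\to[q]$ of a family $H_1,\dots,H_N$, write $S_a=\sum_{c(j)=a}H_j$.

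**Lemma 6** *Let $H_1,\dots,H_N$ be random symmetric $D\times D$ matrices with an arbitrary joint distribution. Suppose that at least three quarters of all colorings satisfy*
$$\mathbb E\|S_1S_2\cdots S_q\|_F^2\le D\theta^q.\tag{5}$$
*Then the family is aligned with probability at most $2D\theta^q$.*

PROOF. Fix an aligned outcome, put $S=\sum_jH_j$, and choose the coloring uniformly. For each color $a$,
$$qS_a-S=\sum_j\big(q\mathbf 1[c(j)=a]-1\big)H_j.$$
The summands are independent and have mean zero, and the square of the $j$th is at most $q^2H_j^2$. By Theorem 4(i) and alignment,
$$\Pr_c\Big[\|qS_a-S\|\ge\frac{\|S\|}{4q}\Big]\le2D\exp\Big(-\frac{p^6}{128q^4}\Big)\le\frac1{4q}.$$
So for at least three quarters of the colorings, none of these $q$ events occurs. For such a coloring, expanding the product gives
$$\|(qS_1)\cdots(qS_q)-S^q\|\le\Big(\Big(1+\frac1{4q}\Big)^q-1\Big)\|S\|^q\le\frac12\|S\|^q.$$
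As $S$ is symmetric, $\|S^q\|=\|S\|^q$. Hence $\|S_1\cdots S_q\|_F\ge\frac12(p^3/q)^q\ge1$.

Let $\mathcal C$ be the set of colorings that satisfy (5). For each aligned outcome, at least half of all colorings lie in $\mathcal C$ and have $\|S_1\cdots S_q\|_F\ge1$. Thus
$$\mathbf 1[\text{aligned}]\le2\,\mathbb E_c\big[\mathbf 1[c\in\mathcal C]\,\|S_1\cdots S_q\|_F^2\big].$$
Taking the expectation over the outcome proves the lemma. □

We will verify (5) through the following observation:
$$S_1,\dots,S_q\text{ independent and all }\|\mathbb ES_a^2\|\le\theta\quad\Longrightarrow\quad(5).\tag{6}$$
To see this, apply $\mathbb E\|S_aA\|_F^2=\operatorname{tr}(A^T\mathbb E[S_a^2]A)\le\theta\|A\|_F^2$ to one factor at a time.

**Lemma 7** *Every bucket satisfies*

(i) $\|Y_b-J_b\|\le2$;

(ii) $-W_b\preceq J_b\preceq W_b$ *and* $J_b^2\preceq\max\{1,\|Y_b\|^2\}\,W_b$;

(iii) $\|W_b\|\le4\max\{1,\|Y_b\|,\|Q_b\|\}^6$.

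PROOF. We drop the subscript $b$.

(i) Let $x$ be a unit vector with $Px=0$. Then $x^T\Theta x\le1$, so $\|\Delta x\|\le1$ and $\|\Gamma x\|\le1$. Put $y=x^TQx$. Since $\sum X_i^4\preceq Q$,
$$y^2\le x^TQ^2x=x^T\Big(\sum X_i^4\Big)x+x^T\Gamma x\le y+1.$$
Thus $y\le2$, and $\|Yx\|^2=y+x^T\Delta x\le3$. This shows $\|Y(I-P)\|\le2$. The matrix $Y-J$ is the symmetric part of $Y(I-P)$, so (i) follows.

(ii) Since $P\preceq\Theta$, we have $P+YPY\preceq W$. Expanding $(P\mp PY)^T(P\mp PY)\succeq0$ gives $\pm2J\preceq P+YPY$, which proves the first claim. The second follows from
$$J^2\preceq\tfrac12(PY^2P+YPY)\preceq\max\{1,\|Y\|^2\}(P+YPY).$$

(iii) Let $\Lambda=\max\{1,\|Y\|,\|Q\|\}$. Each of $\Delta$ and $\Gamma$ is a difference of two positive semidefinite matrices of norm at most $\Lambda^2$. Hence $\|\Theta\|\le2\Lambda^4$ and $\|W\|\le4\Lambda^6$. □

Every monomial of $W_b$ requires a collision. The next lemma turns this into a second-moment bound. Its proof is in Appendix 9.1.

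**Lemma 8** *Let $X_i$ be independent, mean-zero, symmetric matrices with $\|X_i\|\le1$ and $\|\sum\mathbb EX_i^2\|\le v$, where $v\ge1$. Hash them into $\mu$ buckets by an independent, fully random function. Then*
$$\Big\|\mathbb E\Big(\sum_bW_b\Big)^2\Big\|=O\big((pv)^{12}/\mu\big).$$

**Lemma 9** *Consider a system with range 1 and variance $v\ge1$, and let $m\ge(pv)^{30}$. Let the pairs $(Z_i,h(i))\in\{0,1\}^\ell\times[m]$ be uniform and $12q$-wise independent, and put $X_i=f_i(Z_i)$. With probability at least $1-6mD\,m^{-q/2}$,*
$$\Big\|\sum_bJ_b\Big\|\le p^{43}\quad\text{and}\quad\Big\|\sum_bJ_b^2\Big\|\le p^{55}.$$

PROOF. We apply Lemma 6, with $\theta=m^{-1/2}$, to $2m+1$ families.

*Families within a bucket.* Fix $b$, and take either $H_i=\mathbf 1[h(i)=b]X_i$ or $H_i=\mathbf 1[h(i)=b]X_i^2$, for $i\in[n]$. Fix a coloring of $[n]$. Each term in the expansion of $\|S_1\cdots S_q\|_F^2$ depends on at most $2q$ pairs, so we may verify (5) under full independence. The $S_a$ are then independent, and
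$$\mathbb ES_a^2\preceq\sum_{c(i)=a}\mathbb EH_i^2+\Big(\sum_{c(i)=a}\mathbb EH_i\Big)^2.$$
For both families the right side has norm at most $v/m+(v/m)^2\le\theta$. So (6) applies.

*The family of buckets.* Take $H_b=W_b$ for $b\in[m]$. By Chebyshev's inequality, all but a fraction $4q^2/m\le\frac14$ of the colorings of $[m]$ use every color at least $m/(2q)$ times. Fix such a coloring.

Each monomial of $W_b$ depends on at most six pairs. So each term of $\|S_1\cdots S_q\|_F^2$ depends on at most $12q$ pairs, and we may again assume full independence.

Condition on the color of the bucket $h(i)$ for every $i$. This assigns disjoint sets of indices to the colors. The indices of each color are hashed independently and uniformly into the buckets of that color. Thus $S_1,\dots,S_q$ are conditionally independent. A subset of the summands still has variance $v$, so Lemma 8 bounds the norm of each conditional second moment by $O(q(pv)^{12}/m)\le\theta$. Applying (6) conditionally and averaging gives (5).

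*Conclusion.* With probability at least $1-(2m+1)2D\theta^q$, none of these families is aligned. Assume this.

By (4), $\|Q_b\|<p^6$ for every $b$. The family $\mathbf 1[h(i)=b]X_i$ has sum $Y_b$ and sum of squares $Q_b$, so $\|Y_b\|<p^6$ as well. Lemma 7(iii) now gives $\|W_b\|\le p^{37}$. A second use of (4) gives $\|\sum_bW_b\|<p^{43}$. Both claims follow from Lemma 7(ii). □

We return to a round $(h,g)$. For $y\in[M]$, let $Y_b(y)$ and $J_b(y)$ be the matrices of bucket $b$ formed from $X_i=f_i(g(i,y))$. Write $\operatorname{avg}$ for the average over $y\in[M]$. If $m\ge(pv)^{30}$ and $v\ge1$, then the round has $q\le p$, as we have been assuming. The following moment calculation is proved in Appendix 9.2.

**Lemma 10** *Consider a system with range 1 and variance $v\ge1$, and a round with $m\ge(pv)^{30}$. With probability at least $1-2Dm^{-q}$,*
$$\Big\|\operatorname{avg}\sum_bY_b(y)\Big\|\le1\quad\text{and}\quad\Big\|\operatorname{avg}\sum_bY_b(y)^2\Big\|\le v+1.$$

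**Lemma 11** *Consider a system with range $R$ and variance $v\ge R^2$, and a round with $(pv/R^2)^{30}\le m\le2^p$. The tables $(h,g)$ determine a system $f'_1,\dots,f'_m$ on the alphabet $[M]$, of range $4R$, with the following property. For every fixed input $z$, with probability at least $1-e^{-2p}$,*

(i) *the new system has variance $(1+\frac1p)v+p^{57}R^2$, and*

(ii) $\big\|\sum_if_i(Z_i)-\sum_bf'_b(z_b)\big\|\le p^{44}R$.

PROOF. By scaling, assume $R=1$. Define
$$F_b(y)=Y_b(y)-J_b(y),\qquad f'_b=F_b-\operatorname{avg}F_b.$$
These functions have mean zero, and they have range 4 by Lemma 7(i).

Apply Lemma 9 to the input $z$ and to each of the $M$ constant inputs $(y,\dots,y)$. Apply Lemma 10 as well. Since $m^{q/2}\ge2^{15p}$ and $m\le2^p$, the total failure probability is at most
$$(M+1)\,6mD\,m^{-q/2}+2Dm^{-q}\le14\,m^7D\,m^{-q/2}\le e^{-2p}.$$
Suppose that nothing fails.

We have $\operatorname{avg}(f'_b)^2\preceq\operatorname{avg}F_b^2$ and $F_b^2\preceq(1+\frac1p)Y_b^2+(1+p)J_b^2$. So the new variance is at most
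$$\Big(1+\frac1p\Big)(v+1)+(1+p)p^{55},$$
which proves (i).

By (3), $\sum_if_i(Z_i)=\sum_bY_b(z_b)$. The difference in (ii) is therefore
$$\sum_bJ_b(z_b)+\operatorname{avg}\sum_bY_b(y)-\operatorname{avg}\sum_bJ_b(y).$$
Its norm is at most $2p^{43}+1\le p^{44}$. □

PROOF (**of Theorem 2**). *The generator.* Let $u_t=\lceil p/2^{t-1}\rceil$ and $m_t=2^{u_t}$. Let $T$ be the last index with $u_T\ge3000\lg p$. For large $p$ we have
$$1\le T\le\lg p,\qquad u_t\le2u_{t+1},\qquad u_T=O(\log p).$$
Take $T$ independent rounds with parameters $m_1,\dots,m_T$. Round 1 outputs $Z_1,\dots,Z_n$. For $t\ge2$, round $t$ outputs $m_{t-1}$ symbols of $6u_{t-1}$ bits each, and these form the input of round $t-1$. The input of round $T$ is a further independent table, which is $2p$-wise independent.

Round 1 has $q=30$ and costs $O(\ell+\log n+p)$ bits. Round $t\ge2$ costs $O(\lceil30p/u_t\rceil u_t)=O(p)$ bits. The last table costs $O(p\log p)$ bits. This gives the stated seed length.

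Computing $Z_i$ takes $2T+1$ table evaluations. We follow $i$ through the $T$ hash functions, read the last table, and return through the $T$ tables $g$. The outputs are uniform and 4-wise independent because this holds for every fixed input of round 1.

*The error.* We may assume $R>0$. Put $R_0=\max\{R,\sqrt v/p^{46}\}$ and $v_0=p^{92}R_0^2\ge v$. Define
$$R_t=4^tR_0,\qquad v_t=\Big(1+\frac1p\Big)v_{t-1}+p^{57}R_{t-1}^2.$$
For $t\le T$ we have $R_t\le p^2R_0$. Hence $v_t\le(1+\frac2p)v_{t-1}$, and so $v_0\le v_t\le2v_0$. It follows that $1\le v_t/R_t^2\le2p^{92}$. Since $m_t\ge p^{3000}$, the numerical hypotheses of Lemma 11 hold in every round.

Let $f^{(0)}=f$, and let $f^{(t)}$ be the system that round $t$ derives from $f^{(t-1)}$. The system $f^{(t-1)}$ depends only on rounds $1,\dots,t-1$. The input of round $t$ depends only on rounds $t+1,\dots,T$ and the last table. We may therefore condition on both and apply Lemma 11 to round $t$, provided that $f^{(t-1)}$ has variance $v_{t-1}$.

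Consequently, outside an event of probability at most $Te^{-2p}$, the system $f^{(T)}$ has variance $2v_0$ and
$$\Big\|\sum_if_i(Z_i)-\sum_bf_b^{(T)}(z_b)\Big\|\le p^{44}\sum_{t<T}R_t\le p^{46}R_0=\sqrt{v_0}.$$
Here $z$ is the last table.

Now condition on any choice of the rounds for which $f^{(T)}$ has variance $2v_0$. By $2p$-wise independence and (2),
$$\mathbb E\operatorname{tr}\Big(\sum_bf_b^{(T)}(z_b)\Big)^{2p}\le D\big(C_0(\sqrt{2pv_0}+p^3R_0)\big)^{2p}\le D\big(2C_0\sqrt{pv_0}\big)^{2p}.$$
By Markov's inequality, this sum has norm at most $2e^2C_0\sqrt{pv_0}$, except with probability $De^{-4p}\le e^{-3p}$.

The total failure probability is at most $Te^{-2p}+e^{-3p}\le e^{-p}$. With $C=2e^2C_0+1$, the total norm is at most
$$C\sqrt{pv_0}\le C\sqrt{pv}+Cp^{46.5}R\le C\sqrt{pv}+p^{47}R.\qquad\Box$$

## 4. PROOFS OF THEOREMS 3 AND 1

As in the block construction of [12], the matrix is a stack of hashing matrices. One generator produces a single block. A second generator produces the seeds of all the blocks.

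PROOF (**of Theorem 3**). Let $c\ge p_0$ be a large integer constant, and put
$$p=\Big\lceil\log\frac r\delta\Big\rceil+c,\qquad\bar p=\lceil2L\rceil+c,\qquad s=\lceil6\bar p^{143}/\epsilon\rceil.$$
Let $B$ be the least power of two that is at least $\max\{r,\,18C^2pr/(\epsilon^2s)\}$, and let $k=Bs$. Then $k$ and $s$ obey the stated bounds. For large $c$ we also have
$$B+r\le\frac{3r}\epsilon\le e^{\bar p},\qquad\sqrt2\,e^{-\bar p/2}\le\frac\epsilon3,\qquad e^{-p}+se^{-\bar p}\le\delta.\tag{7}$$

*The construction.* The inner generator is that of Theorem 2, with parameter $\bar p$ and $d$ outputs of $1+\lg B$ bits. Read its $j$th output as a sign $\sigma_j$ and a row $h(j)\in[B]$. For a seed $y$, let $H(y)$ be the $B\times d$ matrix with $j$th column $\sigma_je_{h(j)}$.

The outer generator has parameter $p$. Its $s$ outputs $y_1,\dots,y_s$ are seeds for the inner generator. Let $\Phi$ be the vertical stack of the matrices $H(y_i)/\sqrt s$. Both generators have seed length $O(\log d+L\log L)$. Computing a column takes $s$ evaluations of each.

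*One block.* Let the columns of $U\in\mathbb R^{d\times r}$ be an orthonormal basis of the subspace, and let $u_j^T$ be its rows. Put
$$A(y)=U^TH(y)^TH(y)U-I=\sum_{i\ne j}\mathbf 1[h(i)=h(j)]\,\sigma_i\sigma_j\,u_iu_j^T.$$
We must show that $\|\frac1s\sum_iA(y_i)\|\le\epsilon$ with probability at least $1-\delta$.

For uniform $y$, 4-wise independence gives $\mathbb EA=0$ and
$$\begin{aligned}\mathbb EA^2&=\frac1B\sum_{i\ne j}\big(\|u_j\|^2u_iu_i^T+u_iu_i^Tu_ju_j^T\big)\\&=\frac1B\Big((r+1)I-2\sum_j\|u_j\|^2u_ju_j^T\Big)\preceq\frac{2r}BI.\end{aligned}\tag{8}$$

Next, $H(y)U=\sum_j\sigma_je_{h(j)}u_j^T$. Replace each summand $X$ by $\begin{pmatrix}0&X\\X^T&0\end{pmatrix}$, which preserves the norm of the sum. This gives a system of order $B+r$, range 1, and variance $\max\{r/B,1\}=1$. By Theorem 2, $\|H(y)U\|\le\bar p^{48}$ except with probability $e^{-\bar p}$. Therefore
$$\Pr\big[\|A\|>\bar p^{96}\big]\le e^{-\bar p}.\tag{9}$$

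*All blocks.* Let $\tilde A=A\cdot\mathbf 1[\|A\|\le\bar p^{96}]$. For a unit vector $x$, Cauchy–Schwarz with (8) and (9) gives
$$|x^T(\mathbb E\tilde A)x|=|x^T\mathbb E(A-\tilde A)x|\le(\mathbb E\|Ax\|^2)^{1/2}e^{-\bar p/2}\le\sqrt2\,e^{-\bar p/2}.$$
So $\|\mathbb E\tilde A\|\le\epsilon/3$ by (7).

Consider the system of $s$ copies of $(\tilde A-\mathbb E\tilde A)/s$. It has order $r\le e^p$, range $2\bar p^{96}/s$, and variance $2r/k$. By Theorem 2, except with probability $e^{-p}$,
$$\Big\|\frac1s\sum_i\tilde A(y_i)\Big\|\le C\sqrt{\frac{2pr}k}+\frac{2p^{47}\bar p^{96}}s+\frac\epsilon3\le\epsilon.$$
Each $y_i$ is uniform. By (9), $A(y_i)=\tilde A(y_i)$ for all $i$, except with probability $se^{-\bar p}$. The last inequality in (7) completes the proof. □

PROOF (**of Theorem 1**). Apply Theorem 3 with $r=1$ and parameters $\epsilon/3$ and $\delta/2$. The resulting matrix has
$$k'=O\Big(\frac1{\epsilon^2}\log\frac1\delta+\frac{L^{143}}\epsilon\Big)$$
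rows. If $1/\epsilon\ge L^{143}$, this is already of the required order.

Otherwise $L\le143\log L+\log\frac1\delta$. So $L=O(\log\frac1\delta)$ and $k'=L^{O(1)}$. We now use the following result of [3, Theorem 2.2]: a matrix with $k=O(\frac1{\epsilon^2}\log\frac1\delta)$ rows, whose entries are uniform in $\{\pm1/\sqrt k\}$ and $O(\log\frac1\delta)$-wise independent, satisfies (1) with probability at least $1-\delta$.

Multiply on the left by an independent matrix of this kind, with $k'$ columns and parameters $\epsilon/3$ and $\delta/2$. It has $L^{O(1)}$ entries, so it costs $O(L\log L)$ bits and adds $L^{O(1)}$ time per column. The product satisfies (1) with probability at least $1-\delta$. Each of its columns has at most $k=O(L^{144}/\epsilon)$ non-zero entries. □

## 5. A LOWER BOUND

The following standard observation shows how much room remains.

**Proposition 12** *Let $k<d$. If a $k\times d$ matrix determined by $w$ random bits satisfies (1) with probability at least $1-\delta$ for every $x$, then $w\ge\max\{\lg\frac1\delta,\lg\frac dk\}$.*

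PROOF. A non-zero vector in the kernel of one matrix of the family violates (1) with probability at least $2^{-w}$. If $2^wk<d$, then some non-zero vector lies in the kernel of every matrix of the family. □

In particular, when $d\ge k^2$, the seed length in Theorem 1 is optimal up to a factor $O(\log\log\frac1{\epsilon\delta})$.

## 6. SPARSIFYING GRAPHS IN SMALL SPACE

A weighted subgraph $H$ is an *$\epsilon$-sparsifier* of $G$ if their Laplacians satisfy $(1-\epsilon)\mathcal L_G\preceq\mathcal L_H\preceq(1+\epsilon)\mathcal L_G$. Doron, Murtagh, Vadhan, and Zuckerman [6] derandomized the sampling algorithm of Spielman and Srivastava [18] by bounded independence. On $N$ vertices they obtain $\tilde O(N^{1+2/t}/\epsilon^2)$ edges in space $\tilde O(t\log N)$. For $\tilde O(N/\epsilon^2)$ edges, this is space $\log^{2-o(1)}N$. We keep their plan of enumerating and testing seeds, and replace the generator.

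**Theorem 13** *Let $G$ be a connected simple graph on $N$ vertices, and let $1/\epsilon\le N$ be an integer. An $\epsilon$-sparsifier of $G$ with*
$$O\Big(\frac{N\log N}{\epsilon^2}+\frac{N\log^{48}N}\epsilon\Big)$$
*edges can be computed deterministically in space $O(\log N\log\log N)$.*

PROOF. Write $\mathcal L=\mathcal L_G$. Murtagh, Reingold, Sidford, and Vadhan [14] show that a spectral approximation to the pseudoinverse $\mathcal L^+$, with any constant relative error, can be computed deterministically in space $O(\log N\log\log N)$. So we have access to a symmetric matrix $K$ with
$$\tfrac12\mathcal L^+\preceq K\preceq2\mathcal L^+.$$
The non-zero eigenvalues of $\mathcal L^+$ lie in $[1/N,N^2]$. By starting with a smaller error, rounding, and projecting off the all-ones vector, we may assume that the entries of $K$ are $O(\log N)$-bit rationals with a common denominator.

*Sampling.* For an edge $e$ with signed incidence vector $\chi_e$, put $\tau_e=\chi_e^TK\chi_e$ and $a_e=(\mathcal L^+)^{1/2}\chi_e$. Then
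$$\tau_e\ge\frac1N,\qquad\sum_e\tau_e\le2N,\qquad\|a_e\|^2\le2\tau_e,\qquad\sum_ea_ea_e^T\preceq I.$$
Let $p=\lceil\lg N\rceil+p_0$ and $\lambda=C_1(p/\epsilon^2+p^{48}/\epsilon)$, where $C_1$ is a large integer. Let $\pi_e$ be the least power of two that is at least $\min\{1,\lambda\tau_e\}$.

Use the $O(\log N)$-bit output $Z_e$ of Theorem 2 to give $e$ the weight $\xi_e=1/\pi_e$ with probability $\pi_e$, and the weight $\xi_e=0$ otherwise. The system $f_e=(\xi_e-1)a_ea_e^T$ has range $2/\lambda$ and variance $2/\lambda$. So, with probability at least $1-e^{-p}$,
$$\eta:=\big\|(\mathcal L^+)^{1/2}(\mathcal L_H-\mathcal L)(\mathcal L^+)^{1/2}\big\|\le C\sqrt{\frac{2p}\lambda}+\frac{2p^{47}}\lambda\le\frac\epsilon8.$$
The expected number of edges is at most $4\lambda N$. By Markov's inequality, some seed gives both $\eta\le\epsilon/8$ and at most $8\lambda N$ edges.

*Testing.* Let $t$ be the least power of two that is at least $2\lg N$. Enumerate the seeds, which have $O(\log N\log\log N)$ bits. Output the first $H$ that has at most $8\lambda N$ edges and satisfies
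$$\operatorname{tr}\big(K(\mathcal L_H-\mathcal L)\big)^t\le(\epsilon/2)^t.\tag{10}$$
The left side equals $\operatorname{tr}X^t$ for $X=K^{1/2}(\mathcal L_H-\mathcal L)K^{1/2}$. We have
$$\eta/2\le\|X\|\le2\eta,\qquad\|X\|^t\le\operatorname{tr}X^t\le(2\|X\|)^t.$$
So (10) holds whenever $\eta\le\epsilon/8$, and (10) implies $\eta\le\epsilon$. The algorithm therefore outputs an $\epsilon$-sparsifier.

The trace is computed exactly by $O(\log\log N)$ matrix squarings. Each is a logarithmic-space computation on an input of polynomial length. Composing these with the generator and the computation of $K$ takes space $O(\log N\log\log N)$. □

## 7. DISCUSSIONS

The main question left open is the factor $\log p$ in Theorem 2. Each of our $\Theta(\log p)$ rounds spends $\Theta(p)$ fresh bits to keep its own failure probability below $e^{-p}$, and we do not know how to share these bits between rounds. The load-balancing hash families of [1] lose the same factor.

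A second question is whether the term $p^{47}R$ can be replaced by $O(pR)$. This would give sparsifiers with $O(N\log N/\epsilon^2)$ edges in the same space. It would also be a step toward the sparsity of [12] with a nearly logarithmic seed.

Finally, the Bernstein inequality itself loses a logarithm for subspace embeddings. Reaching $O(r/\epsilon^2)$ rows with our seed length appears to need a generator for finer matrix inequalities.

## 8. REFERENCES

[1] L. E. Celis, O. Reingold, G. Segev, and U. Wieder. Balls and bins: Smaller hash families and faster evaluation. *SIAM J. Comput.*, 2013.

[2] C.-F. Chen, J. Garza-Vargas, J. A. Tropp, and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.

[3] K. L. Clarkson and D. P. Woodruff. Numerical linear algebra in the streaming model. In *STOC*, 2009.

[4] M. B. Cohen. Nearly tight oblivious subspace embeddings by trace inequalities. In *SODA*, 2016.

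[5] A. Dasgupta, R. Kumar, and T. Sarlós. A sparse Johnson–Lindenstrauss transform. In *STOC*, 2010.

[6] D. Doron, J. Murtagh, S. Vadhan, and D. Zuckerman. Spectral sparsification via bounded-independence sampling. In *ICALP*, 2020.

[7] A. Garg, Y. T. Lee, Z. Song, and N. Srivastava. A matrix expander Chernoff bound. In *STOC*, 2018.

[8] P. Gopalan, D. M. Kane, and R. Meka. Pseudorandomness via the discrete Fourier transform. *SIAM J. Comput.*, 2018.

[9] D. Heidary. SparseStack is an optimal oblivious subspace embedding. arXiv:2609.02978.

[10] T. S. Jayram and D. P. Woodruff. Optimal bounds for Johnson–Lindenstrauss transforms and streaming problems with subconstant error. *ACM Trans. Algorithms*, 2013.

[11] D. M. Kane, R. Meka, and J. Nelson. Almost optimal explicit Johnson–Lindenstrauss families. In *RANDOM*, 2011.

[12] D. M. Kane and J. Nelson. Sparser Johnson–Lindenstrauss transforms. *J. ACM*, 2014.

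[13] Z. S. Karnin, Y. Rabani, and A. Shpilka. Explicit dimension reduction and its applications. *SIAM J. Comput.*, 2012.

[14] J. Murtagh, O. Reingold, A. Sidford, and S. Vadhan. Derandomization beyond connectivity: Undirected Laplacian systems in nearly logarithmic space. In *FOCS*, 2017.

[15] J. Nelson and H. L. Nguyen. OSNAP: Faster numerical linear algebra algorithms via sparser subspace embeddings. In *FOCS*, 2013.

[16] G. Pisier. An inequality for $p$-orthogonal sums in non-commutative $L_p$. *Illinois J. Math.*, 2000.

[17] J. P. Schmidt, A. Siegel, and A. Srinivasan. Chernoff–Hoeffding bounds for applications with limited independence. *SIAM J. Discrete Math.*, 1995.

[18] D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. *SIAM J. Comput.*, 2011.

[19] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.

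[20] A. Wigderson and D. Xiao. Derandomizing the Ahlswede–Winter matrix-valued Chernoff bound using pessimistic estimators, and applications. *Theory of Computing*, 2008.

[21] Z. Xun and D. Zuckerman. Near-optimal averaging samplers and matrix samplers. In *CCC*, 2025.

## 9. APPENDIX

### 9.1 Proof of Lemma 8

PROOF. Put $S=\sum_bW_b$. By the definition of $W_b$, the matrix $S$ is a sum of terms
$$\mathbf 1[h\text{ is constant on }\mathcal I]\cdot(\text{a product of matrices }X_i,\ i\in\mathcal I),$$
where $2\le|\mathcal I|\le6$. The list of terms does not depend on $\mu$.

Consider two such sets $\mathcal I$ and $\mathcal I'$. The probability that $h$ is constant on each is $\mu^{-j}$, where $j=|\mathcal I|+|\mathcal I'|-2$ if the sets are disjoint, and $j=|\mathcal I\cup\mathcal I'|-1$ otherwise. In both cases $1\le j\le10$. So there are matrices $A_1,\dots,A_{10}$, independent of $\mu$, such that
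$$\mathbb ES^2=\sum_{j=1}^{10}A_j\mu^{-j}\qquad\text{for every positive integer }\mu.\tag{11}$$

We bound the coefficients by evaluating (11) at small $\mu$. Condition on $h$. By (2), $\mathbb E\|Y_b\|^{12}=O((pv)^{12})$.

The matrix $Q_b-\mathbb EQ_b$ is a sum of independent mean-zero matrices of norm at most 1. Its variance is at most $\|\sum\mathbb EX_i^4\|\le v$, and $\|\mathbb EQ_b\|\le v$. So (2) also gives $\mathbb E\|Q_b\|^{12}=O((pv)^{12})$.

By Lemma 7(iii), $\mathbb E\|W_b\|^2=O((pv)^{12})$. Hence $\|\mathbb ES^2\|=O((pv)^{12})$ for $\mu=1,\dots,10$.

The $10\times10$ matrix $(\mu^{-j})_{\mu,j}$ is a Vandermonde matrix with rescaled rows, so it is invertible. Each $A_j$ is therefore a fixed linear combination of these ten values of (11). Thus $\|A_j\|=O((pv)^{12})$. Since (11) has no constant term, the lemma follows. □

### 9.2 Proof of Lemma 10

PROOF. Fix $h$. For $y\in[M]$, let $V_y$ denote either
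$$\sum_bY_b(y)\qquad\text{or}\qquad\sum_bY_b(y)^2-\sum_i\mathbb Ef_i^2.$$
It suffices to show, in both cases, that $\Pr[\|\operatorname{avg}V_y\|>1]\le Dm^{-q}$.

Each term in the expansion of $\operatorname{tr}(\operatorname{avg}V_y)^{2q}$ depends on at most $4q$ entries of $g$. So we may compute its expectation under full independence. The $V_y$ are then independent and have mean zero. By (2) with $j\le4q$, and the triangle inequality,
$$\big(\mathbb E\|V_y\|^{2q}\big)^{1/2q}\le O(mp^2v)\le m^2.$$

Expand the trace over sequences $(y_1,\dots,y_{2q})\in[M]^{2q}$. A sequence in which some value occurs exactly once contributes zero. Every other sequence has at most $q$ distinct values, and there are at most $M^qq^{2q}$ such sequences. By Hölder's inequality, each satisfies $|\mathbb E\operatorname{tr}V_{y_1}\cdots V_{y_{2q}}|\le Dm^{4q}$. Since $M=m^6$ and $q^2\le m$,
$$\mathbb E\operatorname{tr}(\operatorname{avg}V_y)^{2q}\le D\Big(\frac{q^2m^4}M\Big)^q\le Dm^{-q}.$$
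Markov's inequality completes the proof. □
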